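\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Full}{Full}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\vol}{vol}
\newcommand{\D}{\mathrm{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\defbold}{\textbf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{qu_intro}{Question}

\title{Lattices in locally compact piecewise full groups}
\author{Claude}
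\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Neretin's groups, the best known non-discrete locally compact piecewise full groups, have no lattices.
We show that this is not true of piecewise full groups in general: there is one that is non-discrete, compactly presented and simple, and whose lattices are precisely the conjugates of Thompson's group $V$.
For the whole class of locally compact piecewise full groups singled out by Garrido and Reid, we prove that every lattice is cocompact and that one identity neighbourhood meets all lattices trivially.
For the tree almost automorphism groups defined by self-similar groups of finite type, we give a finite criterion for the existence of a lattice, describe the lattices, and show that they form finitely many conjugacy classes.
As an application, the locally compact completion of R\"over's group has no lattice.
\end{abstract}

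\maketitle

\section{Introduction}

Groups of homeomorphisms of the Cantor set $X$ that are closed under cutting and pasting, called \emph{piecewise full groups} (or topological full groups), are one of the main sources of simple totally disconnected locally compact (t.d.l.c.) groups.
Garrido and Reid showed in \cite{GR1} that the compact-open topology never makes such a group locally compact and non-discrete.
In \cite{GR2} they identified the topologies that do, and arrived at a class $\sA$ of t.d.l.c.\ groups whose derived subgroups are open, non-discrete, compactly generated and simple.
The class contains Neretin's groups \cite{Kap} and their relatives in \cite{BEW,CDM,Led}.
It is also large: every non-discrete, compactly generated, locally decomposable simple group is an open subgroup of a simple member of $\sA$.

A basic problem about compactly generated simple groups is to decide which of them contain lattices \cite[Problem 6.1]{CM}.
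For $\sA$, all the earlier results that we know of are negative.
Bader, Caprace, Gelander and Mozes \cite{BCGM} proved that Neretin's groups have no lattices, which gave the first simple examples of this phenomenon.
Lederle \cite{Led} extended this to some coloured Neretin groups.
Zheng \cite{Zheng} extended it to all the non-discrete ones, by classifying their invariant random subgroups.

Here we show that groups in $\sA$ can have lattices, and that these include very familiar groups.
Every Higman--Thompson group $V_{d,r}$ is a cocompact lattice in a compactly presented group in $\sA$ (Theorem~\ref{thm:V}).
When $d$ is even, the ambient group is simple and $V_{d,r}$ is its \emph{only} lattice up to conjugacy.
In particular, Thompson's group $V$ is a lattice in a non-discrete simple group; the corresponding question for Thompson's group $T$ was raised by Le Boudec and Wesolek \cite{LBW}.
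Simple lattices in non-discrete simple groups were found earlier by Le Boudec \cite{LB1}, among groups acting on trees, but those are not finitely presented.

Our second main result, Theorem~\ref{thm:cocompact}, applies to every group $G\in\sA$.
It says that all lattices in $G$ are cocompact, and that a single identity neighbourhood meets all of them trivially.
Moreover, each lattice lies between the derived subgroup and the normaliser of a discrete piecewise full group, whose covolume is bounded in terms of $G$ alone.
This is in sharp contrast with the automorphism group of a regular tree, which has non-uniform lattices and lattices of arbitrarily small covolume.
The uniformly discrete groups of \cite{GR1} reappear as an obstruction: if $G$ has a lattice, then it does not have arbitrarily small non-trivial uniformly discrete subgroups (Corollary~\ref{cor:ample}).
The theorem of \cite{BCGM} is a special case.

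We then solve the existence problem for the groups $V_{d,r}(K)$ of tree almost automorphisms that act locally like a self-similar profinite group $K$ of finite type.
By Theorem~\ref{thm:criterion}, there is a lattice if and only if $K/H\cong (K/H)^d$ as $K$-sets for some finite subgroup $H$, and this can be checked in a finite quotient of $K$.
When lattices exist they form finitely many conjugacy classes, and each is commensurable with the R\"over--Nekrashevych group of a finite self-similar group (Proposition~\ref{prop:finite}).
The criterion shows that the simple group built by Barnea, Ershov and Weigel \cite{BEW} from the Grigorchuk group has no lattice (Corollary~\ref{cor:Rover}).

Elsewhere in $\sA$ the lattices are much more varied: every finitely generated group embeds in one (Proposition~\ref{prop:embed}).
We have no existence criterion at that level of generality, and so the following remains open.

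\begin{qu_intro}
Is there an analogue of Theorem~\ref{thm:criterion} for arbitrary groups in $\sA$?
\end{qu_intro}

\section{First properties of locally compact piecewise full groups}

\subsection{Notation}

The letters $\alpha,\beta,\delta,\varepsilon,\kappa$ denote clopen subsets of the Cantor set $X$.
We write $\alpha^c=X\setminus\alpha$ and call $\alpha$ \defbold{proper} if $\alpha\ne X$.
For $H\le\Homeo(X)$, we write $H_\alpha$ for the subgroup fixing $\alpha^c$ pointwise, and $\D(H)$ for the derived subgroup.

A map $\alpha\to X$, not necessarily injective, is \defbold{piecewise-$H$} if it agrees near each point with an element of $H$.
The piecewise-$H$ homeomorphisms of $X$ form a group $\Full(H)$, and $H$ is \defbold{piecewise full} if $H=\Full(H)$.
We say that $H$ is \defbold{expansive} if the $H$-translates of finitely many clopen sets separate the points of $X$.
A group that preserves $\alpha$ is \defbold{fully compressible on $\alpha$} if it can move any $\beta\subsetneq\alpha$ into any non-empty $\delta\subseteq\alpha$.
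We omit ``on $\alpha$'' when $\alpha=X$.

\begin{definition}
A non-discrete second-countable t.d.l.c.\ group $F\le\Homeo(X)$, acting continuously and minimally, is \defbold{admissible} if $F=\Full(H)$ for some compactly generated, open, expansive subgroup $H$.
The class $\sA$ consists of the groups $G$ with $\D(F)\le G\le F$ for some admissible $F$.
\end{definition}

This is the class $\sA$ of \cite{GR2}, by Corollary 1.5 there.
We use the following facts from that paper.

\begin{theorem}[{\cite[Theorems 1.2 and 1.6, Corollary 1.5]{GR2}}]
Let $F$ be admissible.
For every clopen partition $\mathcal P$ of $X$, the subgroup $\prod_{\alpha\in\mathcal P}F_\alpha$ is open.
The group $\D(F)$ is open, compactly generated, simple and fully compressible.
\end{theorem}

By the open mapping theorem, $\prod_{\alpha\in\mathcal P}F_\alpha$ carries the product topology.
It follows that conjugation by a piecewise-$F$ bijection $\alpha\to\beta$ is an isomorphism $F_\alpha\to F_\beta$ of topological groups.
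It also follows, by minimality, that $F_\alpha$ is non-discrete whenever $\alpha\neq\emptyset$.

Two standard facts about lattices will be used freely.
A lattice meets an open subgroup in a lattice of that subgroup, and cocompactness is preserved.
For closed subgroups $H_1\le H_2\le H_3$, the space $H_3/H_1$ has a finite invariant measure if and only if both $H_3/H_2$ and $H_2/H_1$ do \cite[Lemma 1.6]{Rag}.
The next two lemmas are also well known.

\begin{lemma}\label{lem:extend}
Let $P\le\Homeo(X)$ be piecewise full and fully compressible.
\begin{enumerate}[(i)]
\item For every $\alpha$ and every non-empty $\beta$ there is an injective piecewise-$P$ map $\alpha\to\beta$.
\item If $\delta,\delta'\subsetneq\alpha$, then every piecewise-$P$ bijection $\delta\to\delta'$ extends to an element of $\D(P_\alpha)$.
In particular, $\D(P_\alpha)$ is fully compressible on $\alpha$.
\end{enumerate}
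\end{lemma}

\begin{proof}
For (i), cut $\alpha$ into two proper pieces and move them into disjoint subsets of $\beta$.

For (ii), suppose first that $\delta$ and $\delta'$ are disjoint and do not cover $\alpha$.
By (i) there is a third copy of $\delta$ in the rest of $\alpha$.
The three copies are permuted by a subgroup $\Sym(3)\le P_\alpha$, and one of its $3$-cycles is the required extension.
In general, choose disjoint non-empty sets $\beta\subsetneq\alpha\setminus\delta$ and $\beta'\subsetneq\alpha\setminus\delta'$ that do not cover $\alpha$.
Factor the bijection through a copy of $\delta$ in $\beta$ and a copy in $\beta'$, and apply the first case three times.
\end{proof}

\begin{lemma}\label{lem:normal}
If $H$ is fully compressible on $\alpha$, then so is every normal subgroup $N$ of $H$ that acts non-trivially on $\alpha$.
\end{lemma}

\begin{proof}
Some element of $N$ moves a non-empty clopen subset of $\alpha$ off itself.
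Conjugating, we see that $N$ can move every $\beta\subsetneq\alpha$ off itself.
Let $\emptyset\ne\delta\subseteq\alpha$.
After moving $\beta$ off itself if necessary, we have $\delta\not\subseteq\beta$.
An element that moves $\alpha\setminus(\delta\setminus\beta)$ off itself then sends $\beta$ into $\delta$.
\end{proof}

\subsection{Self-similarity of compact open subgroups}

Until the end of Section~\ref{sec:cocompact}, we fix an admissible group $F$, put $A=\D(F)$, and fix a compact open subgroup $U\le A$.
As $A$ is infinite and simple, it is not profinite, so $U$ has trivial normal core in $A$.
Choose a compact generating set $S$ of $A$ with $1\in S=S^{-1}=USU$.

Call $g\in A$ \defbold{exact on $\alpha$} if $gU_\alpha g^{-1}=U_{g\alpha}$.
In that case $g$ is exact on every clopen subset of $\alpha$, and $g^{-1}$ is exact on $g\alpha$.
Write $\alpha\preceq\beta$ if $g\alpha\subseteq\beta$ for some $g$ that is exact on $\alpha$.
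This relation is transitive and extends inclusion.
The following lemma adapts an argument of Caprace, Reid and Willis \cite[Section 6]{CRW}.

\begin{lemma}\label{lem:kappa}
There is a non-empty proper clopen set $\kappa$ such that $\alpha\preceq\beta$ for all non-empty $\alpha,\beta\subseteq\kappa$.
\end{lemma}

\begin{proof}
The subgroup $U_0=\bigcap_{s\in S}s^{-1}Us$ is open.
Call $\beta$ \emph{thin} if $U_\beta\le U_0$.
If $s\in S$ and both $\beta$ and $s\beta$ are thin, then $s$ is exact on $\beta$.

Since $U$ is compact and acts faithfully, there is a $U$-invariant clopen partition $\mathcal P$ such that the kernel of the action of $U$ on $\mathcal P$ lies in $U_0$.
Every element of $U\setminus U_0$ moves some part off itself.
Hence a clopen set that is not thin contains a part of $\mathcal P$.
Let $\mathcal Q$ be the finite set $\{s\delta: s\in S,\ \delta\in\mathcal P\}$.

We claim that every non-empty $\beta$ satisfies $\delta\preceq\beta$ for some $\delta\in\mathcal Q$.
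If all $A$-translates of $\beta$ were thin, then all of $A$ would be exact on $\beta$, and the non-trivial group $U_\beta$ would lie in the normal core of $U$.
So there is a shortest word $s_n\cdots s_1$ over $S$ for which $s_n\cdots s_1\beta$ is not thin.
The claim is clear if $n=0$.
Otherwise $g=s_{n-1}\cdots s_1$ is exact on $\beta$ and $g\beta$ contains a member of $\mathcal Q$, and the claim follows.

Take $\kappa\in\mathcal Q$ minimal for the preorder $\preceq$.
If $\emptyset\neq\beta\subseteq\kappa$, then $\delta\preceq\beta\preceq\kappa$ for some $\delta\in\mathcal Q$, so $\kappa\preceq\delta\preceq\beta$.
Finally, shrink $\kappa$ if it is not proper.
\end{proof}

We fix such a set $\kappa$.

\section{Every lattice is cocompact}\label{sec:cocompact}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:cocompact}
Let $F$ be admissible.
There are a compact open subgroup $W\le F$ and an integer $n$ with the following property.
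If $\D(F)\le G\le F$ and $\Gamma$ is a lattice in $G$, then there is a fully compressible piecewise full group $P\le F$ such that
\[
\D(P)\le\Gamma\le N_F(P),\qquad W\cap N_F(P)=\{1\},\qquad |W\backslash F/P|\le n .
\]
In particular, $P$ and $N_F(P)$ are cocompact lattices in $F$, and $\Gamma$ is cocompact in $G$ and commensurable with $P\cap G$.
\end{theorem}

Up to and including Proposition~\ref{prop:charts}, $\Gamma$ denotes a lattice in $A$.

\subsection{From a lattice to a discrete piecewise full group}

We first find elements of $\Gamma$ with small support.
The idea of comparing the covolume with the order of a large symmetric group comes from \cite{BCGM}.
Here Lemma~\ref{lem:kappa} provides the symmetric groups, and Cauchy's theorem takes the place of the theory of permutation groups used there.

\begin{lemma}\label{lem:micro}
For every non-empty $\alpha$, the group $\Gamma_\alpha$ is fully compressible on $\alpha$.
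\end{lemma}

\begin{proof}
The group $A$ acts faithfully on the connected locally finite graph with vertex set $A/U$ and edges $\{gU,gsU\}$ for $s\in S$.
An automorphism of prime order greater than the degree that fixes a vertex must fix all its neighbours, and hence the whole graph.
So the set $\pi$ of primes that occur as orders of elements of $U$ is finite.

We show that $\Gamma_\alpha\ne\{1\}$.
Conjugating $\Gamma$ and shrinking $\alpha$, we may assume $\alpha\subseteq\kappa$.
Choose $g_0,g_1$, exact on $\alpha$, such that $g_0\alpha$ and $g_1\alpha$ are disjoint subsets of $\alpha$.
For a binary word $w=w_1\cdots w_k$ put
\[
g_w=g_{w_1}\cdots g_{w_k},\qquad \alpha_w=g_w\alpha,\qquad \beta_w=\alpha_w\setminus(\alpha_{w0}\cup\alpha_{w1}).
\]
Each $g_w$ is exact on $\alpha$.
Hence the finite index $I$ of $U_{\alpha_{w0}}\times U_{\alpha_{w1}}\times U_{\beta_w}$ in $U_{\alpha_w}$ does not depend on $w$.
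Let $m=2^k$ and
\[
B_k=\prod_{|w|=k}U_{\alpha_w}\times\prod_{|w|<k}U_{\beta_w}\times U_{\alpha^c}\ \le\ U,
\]
so that $[B_0:B_k]=I^{m-1}$.
The maps $g_vg_w^{-1}\colon\alpha_w\to\alpha_v$, for $|v|=|w|=k$, define a subgroup $\Sym(m)\le F_\alpha$.
By exactness, it normalises $B_k$.
Thus $O_k=B_k\rtimes\Alt(m)$ is a compact open subgroup of $A$.

Normalise Haar measure so that $A/\Gamma$ has volume $1$.
The image of $O_k$ in $A/\Gamma$ has volume $\vol(O_k)/|\Gamma\cap O_k|$, so
\[
|\Gamma\cap O_k|\ \ge\ \vol(B_0)\,I^{1-m}\,m!/2 .
\]
On the other hand, $|\Gamma\cap O_k|$ divides $|\Gamma\cap U|\cdot m!$, so its $\pi$-part is at most $|\Gamma\cap U|\prod_{p\in\pi}p^m$.
For large $k$, therefore, $\Gamma\cap O_k$ has an element of prime order $p\notin\pi$.
This element lies in the kernel of the restriction homomorphism $O_k\to U_{\alpha^c}$, and so in $\Gamma_\alpha$.

Now let $\alpha\neq\emptyset$ be arbitrary.
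Put $L=A_\alpha\times U_{\alpha^c}$, and let $\Lambda=\Gamma\cap L$, a lattice in $L$.
Given $\beta\subsetneq\alpha$ and a non-empty $\delta\subseteq\alpha$, shrink $\delta$ so that $\beta\cup\delta\ne\alpha$.
By Lemma~\ref{lem:extend} there is $g\in A_\alpha$ with $g(\beta\cup\delta)\subseteq\delta$.
Let $O\le L$ be a compact open subgroup preserving $\beta$ and $\delta$.
By Poincar\'e recurrence on $L/\Lambda$, the group $\Lambda$ meets $Og^jO$ for some $j\ge1$, and every element of this set sends $\beta$ into $\delta$.
So $\Lambda$ is fully compressible on $\alpha$, and Lemma~\ref{lem:normal} applies to $\Gamma_\alpha\unlhd\Lambda$.
\end{proof}

Let $M$ be the subgroup generated by all the $\Gamma_\alpha$ with $\alpha$ proper, and put
\[
P=\Full(M).
\]
As $M$ is a non-trivial normal subgroup of $\Gamma$, the countable group $P$ is fully compressible and is normalised by $\Gamma$.
In the language of Bleak, Elliott and Hyde \cite{BEH}, Lemma~\ref{lem:micro} says that $\Gamma$ is vigorous.
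The first three steps of the next proof follow their methods.

\begin{lemma}\label{lem:P}
We have $\D(P)\le\Gamma$, and $P$ is discrete in $F$.
\end{lemma}

\begin{proof}
\emph{Step 1.}
Let $g\in M$ and $x\in X$.
We claim that all clopen subsets $\delta$ of some neighbourhood of $x$ have the following property:
\begin{equation}\tag{$*$}
\text{for each }\beta\supsetneq\delta\cup g\delta,\text{ some element of }\Gamma_\beta\text{ agrees with $g$ on }\delta .
\end{equation}
Suppose first that $g\in\Gamma_\varepsilon$ with $\varepsilon$ proper.
For $\delta$ close enough to $x$, the set $\varepsilon$ does not contain $\alpha=(\delta\cup g\delta)^c$.
By Lemma~\ref{lem:micro} there is $h\in\Gamma_\alpha$ with $h(\varepsilon\cap\alpha)\subseteq\beta$, and $hgh^{-1}$ is as required.

In general, write $g=g_k\cdots g_1$ with each $g_i$ supported on a proper clopen set.
Choose a proper $\varepsilon$ containing $x$ and all the points $g_i\cdots g_1x$.
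Applying the first case to each $g_i$ gives an element of $\Gamma_\varepsilon$ that agrees with $g$ near $x$.
Now apply the first case to that element.

\emph{Step 2.}
We claim that every injective piecewise-$P$ map $\varphi\colon\alpha\to X$ extends to an element of $\Gamma_\beta$, for any $\beta\supsetneq\alpha\cup\varphi\alpha$.
Suppose that $\alpha\cap\varphi\alpha=\emptyset$.
Partition $\alpha$ into sets $\delta_i$ on each of which $\varphi$ agrees with an element of $M$ satisfying $(*)$.
Choose disjoint non-empty sets $\varepsilon_i\subseteq\beta\setminus(\alpha\cup\varphi\alpha)$.
Extend each $\varphi|_{\delta_i}$ to an element of $\Gamma$ supported on $\delta_i\cup\varphi\delta_i\cup\varepsilon_i$.
These supports are disjoint, so the product extends $\varphi$.
For general $\varphi$, factor it through a copy of $\alpha$ that is properly contained in $\beta\setminus(\alpha\cup\varphi\alpha)$.

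\emph{Step 3.}
Let $u,v\in P_\alpha$ with $\alpha$ proper, and choose disjoint non-empty $\delta,\varepsilon\subseteq\alpha^c$.
By Step 2, there are $u'\in\Gamma_{\alpha\cup\delta}$ and $v'\in\Gamma_{\alpha\cup\varepsilon}$ agreeing with $u$ and $v$ on $\alpha$.
Then $[u,v]=[u',v']\in\Gamma$.
So $\Gamma$ contains the normal subgroup $R=\langle\D(P_\alpha):\alpha\text{ proper}\rangle$ of $P$.

The groups $P_\alpha$ with $\alpha$ proper generate $P$, because a non-trivial element agrees on a small clopen set with a transposition of two small clopen sets.
Given $u\in P_\alpha$ and $v\in P_\beta$ with $\alpha,\beta$ proper, choose a non-empty $\delta\subsetneq\alpha^c$ such that $\beta\cup\delta$ is proper.
Choose $h\in P_{\alpha\cup\delta}$ with $h\alpha\subseteq\delta$.
Modulo $R$, the element $u$ equals $huh^{-1}$, and this commutes with $v$ since both lie in $P_{\beta\cup\delta}$.
So $P/R$ is abelian and $\D(P)\le\Gamma$.

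\emph{Step 4.}
By Lemma~\ref{lem:extend} we have $P=\Full(\D(P))$.
Thus $N=N_F(P)$ is the normaliser of the discrete group $\D(P)$, and so is closed.
Let $u\in N_\alpha$ with $\alpha$ proper, and let $x\in X$.
Choose $p\in P$ with $px\notin\alpha$, and put $q=upu^{-1}\in P$.
Near $x$ we have $qu=up=p$, so $u$ agrees there with $q^{-1}p$.
Hence $N_\alpha=P_\alpha$.
This group is closed and countable, so it is discrete by the Baire category theorem.
Therefore $P$ meets the open subgroup $F_\kappa\times F_{\kappa^c}$ in the discrete group $P_\kappa\times P_{\kappa^c}$.
\end{proof}

\begin{lemma}\label{lem:Plattice}
The group $P\cap A$ is a lattice in $A$.
\end{lemma}

\begin{proof}
Choose a piecewise-$P$ bijection from $X$ onto a proper set $\alpha$.
It conjugates $P$ onto $P_\alpha$, and $A$ onto the open subgroup $\D(F_\alpha)$ of $A_\alpha$.
So it suffices to show that $Q=P_\alpha\cap A$ is a lattice in $A_\alpha$.

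Take $p\in P$ with $p\alpha\subseteq\alpha^c$, and a compact open subgroup $O\le A_{\alpha^c}$ that preserves $p\alpha$.
For $u\in O$, let $\tilde u\in F_\alpha$ be the element that agrees with $p^{-1}up$ on $\alpha$.
The homomorphism $u\mapsto\tilde u$ is continuous, so after shrinking $O$ it takes values in $A$.
Let $C$ be the compact set $\{u\tilde u:u\in O\}$.

The group $\Lambda=\Gamma\cap(A_\alpha\times O)$ is a lattice in $A_\alpha\times O$, and it normalises $Q$.
Let $\lambda=ua\in\Lambda$, where $u\in O$ and $a\in A_\alpha$.
Since $\lambda$ normalises $P$, the commutator $p^{-1}\lambda^{-1}p\lambda$ lies in $P$.
On $\alpha$ it agrees with $\tilde u^{-1}a$.
Hence $\tilde u^{-1}a\in Q$, and $\lambda\in CQ$.

It follows that the closed subgroup $\overline{\Lambda Q}$ is contained in $CQ$, so $Q$ is a cocompact normal subgroup of it.
Since $\overline{\Lambda Q}$ contains $\Lambda$, it has finite covolume in $A_\alpha\times O$.
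So $Q$ is a lattice in $A_\alpha\times O$, and therefore in $A_\alpha$.
\end{proof}

\subsection{Spaces of charts}

The key to cocompactness is that the following condition is preserved by enough elements to be preserved by all of $A$.

\begin{lemma}\label{lem:free}
For every $g\in A$ we have $gPg^{-1}\cap U_\kappa=\{1\}$.
\end{lemma}

\begin{proof}
As $P\cap U$ is finite, there is a non-empty $\alpha\subseteq\kappa$ with $P\cap U_\alpha=\{1\}$.
Put
\[
E=\{g(P\cap A): gPg^{-1}\cap U_\alpha=\{1\}\}\ \subseteq\ A/(P\cap A).
\]
This set is non-empty.
It is also clopen, since it is invariant under the open subgroup $U_\alpha\times A_{\alpha^c}$.
Let $T$ be its stabiliser in $A$.

Suppose that $h$ is exact on $\alpha$ and $h\alpha\subseteq\alpha$.
Then $hU_\alpha h^{-1}\le U_\alpha$, so $h^{-1}E\subseteq E$.
By Lemma~\ref{lem:Plattice}, the open set $E\setminus h^{-1}E$ has measure zero, so it is empty.
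Thus $T$ contains $h$, and with it $hA_{\alpha^c}h^{-1}=A_{(h\alpha)^c}$.
By Lemma~\ref{lem:kappa}, we can place $h\alpha$ inside any non-empty clopen subset of $\alpha$.
Hence $A_\varepsilon\le T$ whenever $\varepsilon\not\supseteq\alpha$.

Now suppose that $\varepsilon\supseteq\alpha$ is proper, and take a non-empty $\delta\subsetneq\alpha$.
By Lemma~\ref{lem:extend}, some $t\in A_{\varepsilon^c\cup\delta}\le T$ sends $\varepsilon^c$ into $\delta$.
Then $t\varepsilon\not\supseteq\alpha$, so $A_\varepsilon=t^{-1}A_{t\varepsilon}t\le T$.

The groups $A_\varepsilon$ with $\varepsilon$ proper generate a non-trivial normal subgroup of the simple group $A$.
So $T=A$, and $E$ is the whole space.
The lemma follows because $\kappa\preceq\alpha$.
\end{proof}

We now enlarge $F/P$ to a space that decomposes as a direct product along every clopen partition.

\begin{definition}
A \defbold{chart} on $\alpha$ is a piecewise-$F$ map $\alpha\to X$.
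Two charts $\varphi,\psi$ are equivalent if near each point of $\alpha$ we have $\psi=p\varphi$ for some $p\in P$.
We write $\cZ(\alpha)$ for the set of equivalence classes.
\end{definition}

The set $\cZ(\alpha)$ is non-empty, and restriction gives a bijection
\begin{equation}\label{eq:product}
\cZ(\alpha\sqcup\beta)=\cZ(\alpha)\times\cZ(\beta).
\end{equation}
A piecewise-$F$ bijection $f\colon\alpha\to\beta$ induces a bijection $[\varphi]\mapsto[\varphi f^{-1}]$ from $\cZ(\alpha)$ to $\cZ(\beta)$.
In particular, $F_\alpha$ acts on $\cZ(\alpha)$.
The class of the identity in $\cZ(X)$ has stabiliser $P$, so $A/(P\cap A)\subseteq F/P\subseteq\cZ(X)$.

\begin{proposition}\label{prop:charts}
There are a compact open subgroup $W_1\le A$ and an integer $n_1$, both independent of $\Gamma$, such that $W_1$ acts freely on $\cZ(X)$ with at most $n_1$ orbits.
\end{proposition}

\begin{proof}
Every chart on $\kappa$ is equivalent to an injective one with proper image, since we can use $P$ to move the images of its pieces apart.
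By Lemma~\ref{lem:extend}, every class is therefore of the form $[g^{-1}|_\kappa]$ with $g\in A$.
That is, the restriction map $A/(P\cap A)\to\cZ(\kappa)$ is onto.
The stabiliser of $[g^{-1}|_\kappa]$ in $F_\kappa$ is $(gPg^{-1})_\kappa$.
By Lemma~\ref{lem:free}, the group $U_\kappa$ acts freely on $\cZ(\kappa)$.

Fix, independently of $\Gamma$, a piecewise-$F$ bijection $j$ from $X$ onto some $\beta\subseteq\kappa$.
By \eqref{eq:product}, $U_\beta$ acts freely on $\cZ(\beta)$.
So $W_1=A\cap j^{-1}U_\beta j$ acts freely on $\cZ(X)$.
Its orbits on $A/(P\cap A)$ all have the same positive measure, so there are finitely many, and $A/(P\cap A)$ is compact.
Consequently the number $t$ of $U_\kappa$-orbits on $\cZ(\kappa)$ is finite.

To bound $t$, choose disjoint sets $\kappa_0,\kappa_1\subseteq\kappa$ that are images of $\kappa$ under elements exact on $\kappa$.
Let $\delta=\kappa\setminus(\kappa_0\cup\kappa_1)$, and let $I$ be the index of $U_{\kappa_0}\times U_{\kappa_1}\times U_\delta$ in $U_\kappa$.
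By freeness, this subgroup has exactly $It$ orbits on $\cZ(\kappa)$.
By exactness, $U_{\kappa_i}$ has $t$ orbits on $\cZ(\kappa_i)$, so \eqref{eq:product} gives $It\ge t^2$.
Thus $t\le I$.
It follows that $U_\beta$ has at most $I\,[U_\kappa:U_\beta\times U_{\kappa\setminus\beta}]$ orbits on $\cZ(\beta)$.
Multiplying this number by $[j^{-1}U_\beta j:W_1]$ gives $n_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cocompact}]
Let $S_1=W_1SW_1$.
By compactness, there is an open subgroup $W\le W_1$ such that $[w,s]\in W_1$ for all $w\in W$ and $s\in S_1^{2n_1+1}$.
Put $n=n_1[W_1:W]$.

Given a lattice $\Gamma$ in $G$, construct $M$ and $P$ from the lattice $\Gamma\cap A$ of $A$.
As $\Gamma$ normalises $\Gamma\cap A$, it normalises $M$ and $P$.
By Lemma~\ref{lem:P} and Proposition~\ref{prop:charts}, we have $\D(P)\le\Gamma$ and $|W\backslash F/P|\le n$.

Write $\Delta=P\cap A$.
The sets $S_1^k\Delta$ for $k\geq1$ are unions of $(W_1,\Delta)$-double cosets, and they increase strictly until they fill $A$.
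So $A=S_1^{n_1}\Delta$.
By the usual Schreier argument, $\Delta$ is generated by $\Delta\cap S_1^{2n_1+1}$.
If $w\in W\cap N_F(P)$, then its commutators with these generators lie in $P\cap W_1=\{1\}$.
So $w$ centralises the non-trivial group $\D(P_\alpha)$ for every non-empty $\alpha$.
It therefore moves no such $\alpha$ off itself, and $w=1$.

Thus $N_F(P)$ is discrete and contains the cocompact subgroup $P$.
The lattices $\Gamma$ and $P\cap G$ both have finite index in the cocompact lattice $N_F(P)\cap G$ of $G$.
\end{proof}

Recall from \cite{GR1} that a subgroup of $\Homeo(X)$ is \defbold{uniformly discrete} if $X$ has a clopen partition such that no part contains two points of one orbit.
It is \defbold{ample}, in the sense of Krieger \cite{Kri}, if it is countable, locally finite and piecewise full, and its elements have clopen fixed-point sets.

\begin{corollary}\label{cor:ample}
Suppose that some group between $\D(F)$ and $F$ has a lattice.
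Then $W$ meets every uniformly discrete or ample subgroup of $F$ trivially.
In particular, all such subgroups are discrete in $F$.
\end{corollary}

\begin{proof}
Let $E$ be a cyclic subgroup of such a group.
By \cite[Proposition 2.8 and Lemma 2.10]{GR1}, $E$ permutes a clopen partition in such a way that an element preserving a part fixes that part pointwise.
Choose one part $\delta$ from each orbit, and define a chart $\varphi$ on $X$ by $\varphi=e^{-1}$ on $e\delta$ for $e\in E$.
Then $E$ fixes $[\varphi]$, whereas $W$ acts freely on $\cZ(X)$.
\end{proof}

In Neretin's group, the rigid permutations of the cones of a given level, taken over all levels, form a non-discrete ample subgroup.
So we recover the theorem of \cite{BCGM}.

\section{Groups with lattices among tree almost automorphism groups}\label{sec:trees}

\subsection{Self-similar groups of finite type}

Fix $d\ge2$ and $r\ge1$.
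Let $\Sigma=\Z/d\Z$, $Y=\Sigma^\N$ and $X=\{1,\dots,r\}\times Y$.
For $w$ in $\Sigma^*$ or in $\{1,\dots,r\}\times\Sigma^*$, let $c_w$ be the map $y\mapsto wy$ defined on $Y$.
Its image is the \defbold{cone} at $w$.

An automorphism $k$ of the tree $\Sigma^*$ has \defbold{sections} $k|_w$, defined by $kc_w=c_{k(w)}\,k|_w$.
These identify $\Aut(\Sigma^*)$ with $\Aut(\Sigma^*)\wr\Sym(d)$.
A subgroup $K$ is \defbold{self-similar} if $K\le K\wr\Sym(d)$.
The \defbold{R\"over--Nekrashevych group} $V_{d,r}(K)$ \cite{Rov,Nek} then consists of the homeomorphisms of $X$ that are given, on the parts of a finite partition into cones, by maps $c_vkc_w^{-1}$ with $k\in K$.
We call these maps the \defbold{pieces} of the homeomorphism.

For trivial $K$ we obtain the Higman--Thompson group $V_{d,r}$, and $V=V_{2,1}$.
By \cite{Hig}, $V_{d,r}$ is finitely presented, and $\D(V_{d,r})$ is simple of index $\gcd(2,d-1)$.
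Every map $c_vc_w^{-1}$ between proper cones extends to an element of $V_{d,r}$.

We say that an infinite closed subgroup $K\le\Aut(\Sigma^*)$ is of \defbold{finite type} if it is an open subgroup of $K\wr\Sym(d)$.
In that case some level stabiliser $B=\St_K(m)$ satisfies $B^d\le K$, and so $B^d\le B$.
We fix such $K$ and $B$ and put $F=V_{d,r}(K)$.

For each finite partition of $X$ into cones, take the product of the copies of $B$ on the parts.
These subgroups form a base of identity neighbourhoods for a t.d.l.c.\ topology on $F$, in which $K^r$ is compact and open (compare \cite{LB2}).
The group $F$ is generated by $V_{d,r}$ and a copy of $K$ on one proper cone, and $V_{d,r}$ is minimal and expansive.
So $F$ is admissible.
Neretin's groups arise from $K=\Aut(\Sigma^*)$.

If $Z$ is a $K$-set, then $K\wr\Sym(d)$ acts on $Z^d=Z^\Sigma$ by $(kz)_{k(a)}=k|_a\,z_a$.
By restriction, $Z^d$ is again a $K$-set.

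\begin{definition}
A \defbold{splitting} of $K$ is a transitive $K$-set $Z$ with finite stabilisers, together with a $K$-equivariant bijection $\theta\colon Z\to Z^d$.
\end{definition}

Given a splitting and $z=(z_1,\dots,z_r)\in Z^r$, define coordinates $z_w\in Z$ at all cones recursively by $\theta(z_w)=(z_{wa})_{a\in\Sigma}$.
For any finite partition of $X$ into cones, the coordinates at the parts can be prescribed freely, and they determine $z$.
For $f\in F$, define $fz$ by
\begin{equation}\label{eq:action}
(fz)_v=kz_w\qquad\text{for each piece }c_vkc_w^{-1}\text{ of }f .
\end{equation}
Since $\theta$ is equivariant, subdividing a piece does not change $fz$.
So \eqref{eq:action} defines an action of $F$ on $Z^r$.

\subsection{The criterion}

\begin{theorem}\label{thm:criterion}
Let $K$ be of finite type, let $F=V_{d,r}(K)$, and let $\D(F)\le G\le F$.
The following are equivalent:
\begin{enumerate}[(i)]
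\item $G$ has a lattice;
\item $K$ has a splitting;
\item there are a transitive $K/B$-set $\Omega$ and a $K$-equivariant map $\mu\colon\Omega^d\to\Omega$ such that $B/B^d$ acts freely and transitively on each fibre of $\mu$.
\end{enumerate}
If $H$ is a point stabiliser in a splitting, then
\begin{equation}\label{eq:index}
[K\wr\Sym(d):K]=d!\,|H|^{d-1}.
\end{equation}
\end{theorem}

Condition (iii) involves only the finite group $K/B^d$, so it can be tested by a finite search.

\begin{proof}
\textbf{(i) $\Rightarrow$ (ii):}
Let $P$ and $\cZ$ be obtained from a lattice as in Section~\ref{sec:cocompact}.
Put $Z=\cZ(\{1\}\times Y)$, with $K$ acting through its copy on this cone.
The maps $c_vc_w^{-1}$ identify the value of $\cZ$ on every cone with $Z$.
Then \eqref{eq:product} gives a $K$-equivariant bijection $\theta\colon Z\to Z^d$.
It also identifies $\cZ(X)$ with $Z^r$, and the action of $F$ is given by \eqref{eq:action}.

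The group $K^r$ is commensurable with $W_1$.
By Proposition~\ref{prop:charts}, $K$ acts on $Z$ with finite stabilisers and with a finite number $t$ of orbits.
Hence $K$ has $t$ orbits on $Z^d$.
The larger group $K\wr\Sym(d)$ has $\binom{t+d-1}{d}$ orbits on $Z^d$, and this exceeds $t$ unless $t=1$.
So $(Z,\theta)$ is a splitting.

\textbf{(ii) $\Rightarrow$ (i):}
Under \eqref{eq:action}, the compact open subgroup $K^r$ acts on $Z^r$ transitively and with finite stabilisers.
So a point stabiliser $P\le F$ is discrete and satisfies $F=K^rP$.
Thus $P$ is a cocompact lattice in $F$, and $P\cap G$ is one in $G$.

\textbf{(ii) $\Rightarrow$ (iii):}
Since $B$ is normal in $K$, all stabilisers of $B$ on $Z$ have the same order $s$.
The stabilisers of its subgroup $B^d$ on $Z\cong Z^d$ have order $s^d$, so $s=1$.
Put $\Omega=B\backslash Z$, and let $\mu$ be the composite $\Omega^d=B^d\backslash Z^d\cong B^d\backslash Z\to B\backslash Z$.

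\textbf{(iii) $\Rightarrow$ (ii):}
Let $K$ act on $\Omega_n=\Omega^{\Sigma^n}$ by $(k\omega)_{k(w)}=k|_w\,\omega_w$.
Applying $\mu$ to each block $(\omega_{wa})_{a\in\Sigma}$ gives an equivariant map $\Omega_{n+1}\to\Omega_n$.
The group $B^{\Sigma^n}/B^{\Sigma^{n+1}}$ acts freely and transitively on its fibres.
Put $Z=\varprojlim\Omega_n$.
Since $B=\varprojlim B/B^{\Sigma^n}$, the group $B$ acts freely and transitively on the fibres of $Z\to\Omega$.
So $K$ is transitive on $Z$, with finite stabilisers.
Separating words by their first letter gives compatible bijections $\Omega_{n+1}\to\Omega_n^d$, and their limit is $\theta$.

For \eqref{eq:index}, note that $K$ is transitive on $Z^d=(K\wr\Sym(d))/(H\wr\Sym(d))$, with stabilisers of order $|H|$.
So its index is $|H\wr\Sym(d)|/|H|$.
\end{proof}

The first part of the proof shows that the group $P$ constructed in Theorem~\ref{thm:cocompact} is always a point stabiliser in $Z^r$ for some splitting.
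This allows us to describe all the lattices.

\begin{proposition}\label{prop:finite}
Let $G$ be as in Theorem~\ref{thm:criterion}.
Then $G$ has only finitely many conjugacy classes of lattices.
Each lattice is commensurable with a conjugate, in $\Homeo(X)$, of $V_{d,r}(H')$ for some finite self-similar group $H'$.
\end{proposition}

\begin{proof}
Let $(Z,\theta)$ be a splitting, and let $z_0\in Z$ have stabiliser $H$.
Write $\theta(z_0)=(k_az_0)_{a\in\Sigma}$ with $k_a\in K$, and put $t_a=c_ak_a$.
For $u=a_1\cdots a_n\in\Sigma^*$ we can write
\[
t_{a_1}\cdots t_{a_n}=c_{\tau(u)}k_u\qquad\text{with }k_u\in K.
\]
This defines a tree automorphism $\tau$ with $t_a=\tau c_a\tau^{-1}$.
We let $\tau$ act on each copy of $Y$ in $X$.
By induction and the equivariance of $\theta$, the coordinate of $(z_0,\dots,z_0)\in Z^r$ at $(i,\tau(u))$ is $k_uz_0$.
So, by \eqref{eq:action}, the stabiliser $P$ of this point consists of the homeomorphisms whose pieces have the form $(\tau c_v\tau^{-1})\,h\,(\tau c_w\tau^{-1})^{-1}$ with $h\in H$.

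For $h\in H$ we have $ht_a=t_{h(a)}h'$, where $h'=k_{h(a)}^{-1}\,h|_a\,k_a$ fixes $z_0$.
Thus $H'=\tau^{-1}H\tau$ is self-similar, and $\tau^{-1}P\tau=V_{d,r}(H')$.
This group is generated by $V_{d,r}$ and a finite subgroup, so $P/\D(P)$ is finite.
Hence, in the situation of Theorem~\ref{thm:cocompact}, there are only finitely many groups between $\D(P)$ and $N_F(P)$, and all of them are commensurable with $P$.

It remains to count the groups $P$.
Construct $(\Omega,\mu)$ from $(Z,\theta)$ as above.
Iterating $\theta$ and reducing modulo $B$ gives a $K$-equivariant map $Z\to\varprojlim\Omega_n$, compatible with the two splittings.
It is a bijection, since $B$ acts freely on both sides with quotient $\Omega$.
There are finitely many pairs $(\Omega,\mu)$ up to isomorphism, so there are finitely many splittings.
Each gives a single $F$-conjugacy class of groups $P$.
This class breaks into finitely many $G$-classes, because $G$ is open and $F/P$ is compact.
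\end{proof}

\begin{corollary}\label{cor:Rover}
The group $V_{d,r}(K)$ has no lattice in either of the following cases:
\begin{enumerate}[(i)]
\item $K$ is the infinitely iterated wreath product of a non-trivial group $E\le\Sym(d)$;
\item $d=2$ and $K$ is the closure of the first Grigorchuk group.
\end{enumerate}
\end{corollary}

The groups in (i) are those of \cite{CDM}; for earlier results on them see \cite{BCGM,Led,Zheng}.
The group in (ii) is the simple group of \cite{BEW}, in which R\"over's group \cite{Rov} is dense.

\begin{proof}
In case (i), the index of $K$ in $K\wr\Sym(d)$ is $d!/|E|$, which is too small for \eqref{eq:index}.

For (ii) we use the standard description of the first level stabiliser \cite[Chapter VIII]{dlH}.
The group $K$ contains the involution $a$ that changes the first letter and has trivial sections.
There is a continuous homomorphism $\chi$ from $K$ onto the dihedral group of order $8$ such that
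\[
\St_K(1)=\{(x,y)\in K^2:\chi(y)=\nu\chi(x)\},
\]
where the automorphism $\nu$ exchanges the two generating reflections.
The fixed subgroup of $\nu$ is the centre, whose preimage lies in $\St_K(1)$.
So $K$ has index $8$ in $K\wr\Sym(2)$, and $(x,x)\in K$ implies $x\in\St_K(1)$.

Suppose that there is a splitting.
By \eqref{eq:index}, its stabilisers have order $4$ and so are abelian.
As $a$ fixes the diagonal of $Z^2$, it fixes some $z\in Z$.
Let $H$ be the stabiliser of $z$, and $H_1$ the stabiliser of $(z,z)\in Z^2$.
These groups are conjugate in $K$, and both contain $a$.
So they meet $\St_K(1)$ in conjugate subgroups $\langle h\rangle$ and $\langle h_1\rangle$ of order $2$.

Since $h_1$ commutes with $a$ and fixes $(z,z)$, we have $h_1=(x,x)$ with $1\ne x\in H$.
Then $x\in\St_K(1)$, so $x=h$.
Thus $h$ is conjugate to $(h,h)$.
By induction $h$ fixes every level of the tree, a contradiction.
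\end{proof}

\section{Example: a simple group whose only lattice is Thompson's group $V$}

Let $C_d\le\Sym(d)$ be the group of translations of $\Sigma=\Z/d\Z$.
An element $k$ of the infinitely iterated wreath product of $C_d$ is specified by labels $\sigma_k(w)\in\Z/d\Z$, where $k(wa)=k(w)(a+\sigma_k(w))$.
The level sums
\[
s_n(k)=\sum_{|w|=n}\sigma_k(w)
\]
are continuous homomorphisms.
Put $s=s_0-s_1+s_2$, and define the closed self-similar group
\[
K=\{k: s(k|_w)=0\text{ for all }w\in\Sigma^*\}.
\]
For $d=2$, the condition is that the seven labels on a vertex, its children and its grandchildren always have even sum.

Any labels on levels $0$ and $1$ can be extended, one level at a time and in infinitely many ways, to an element of $K$.
Moreover, $K$ is the kernel of the surjection $s\colon K\wr C_d\to\Z/d\Z$.
So $K$ is of finite type, and
\begin{equation}\label{eq:complement}
[K\wr\Sym(d):K]=d!,\qquad K\cap\Sym(d)=\{1\}.
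\end{equation}
We may take $B=\St_K(2)$, and then $K/B=C_d\wr C_d$.

\begin{theorem}\label{thm:V}
For this group $K$, let $F=V_{d,r}(K)$.
\begin{enumerate}[(i)]
\item $F$ is non-discrete and compactly presented, and $V_{d,r}$ is a cocompact lattice in $F$.
\item Every lattice in $F$ is conjugate to $V_{d,r}$ or to $\D(V_{d,r})$.
\item If $d$ is even, then $F$ is simple and its lattices are exactly the conjugates of $V_{d,r}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By \eqref{eq:complement}, $K$ acts freely and transitively on $K^d=(K\wr\Sym(d))/\Sym(d)$.
So $Z=K$ and $\theta(k)=k\cdot(1,\dots,1)$ form a splitting.
All the coordinates of $(1,\dots,1)\in Z^r$ equal $1$.
By \eqref{eq:action}, its stabiliser is $V_{d,r}$, which is therefore a cocompact lattice.
A locally compact group with a finitely presented cocompact lattice is compactly presented \cite[Section 8.A]{CH}.

(ii) Let $\Gamma$ be a lattice, with associated group $P$ and splitting $(Z,\theta)$.
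By \eqref{eq:index} and \eqref{eq:complement}, $K$ acts freely on $Z$.
Give $Z$ the complete metric in which $z$ and $kz\neq z$ are at distance $2^{-n}$, where $n$ is largest with $k\in\St_K(n)$.
Consider the map
\[
\Phi\colon Z\to Z,\qquad \Phi(z)=\theta^{-1}(z,\dots,z).
\]
For $k\in K$, all level sums of $(k,\dots,k)$ vanish modulo $d$, so this element lies in $K$.
It fixes one more level than $k$ does, and $\Phi(kz)=(k,\dots,k)\Phi(z)$.
Thus $\Phi$ is a contraction, and has a unique fixed point $z_0$.

All the coordinates of $\bar z=(z_0,\dots,z_0)\in Z^r$ equal $z_0$, so its stabiliser is $V_{d,r}$.
Hence $P$ is conjugate to $V_{d,r}$.
If a point of $Z^r$ is fixed by $V_{d,r}$, then it has the same coordinate at every proper cone, and that coordinate is fixed by $\Phi$.
So $\bar z$ is the only fixed point of $V_{d,r}$, which gives $N_F(V_{d,r})=V_{d,r}$.
By Theorem~\ref{thm:cocompact}, a conjugate of $\Gamma$ lies between $\D(V_{d,r})$ and $V_{d,r}$.
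The former has index at most $2$ in the latter, so (ii) follows.

(iii) Now $V_{d,r}$ is perfect, and it only remains to show that $F=\D(F)$.
Let $\chi(k)\in F/\D(F)$ be the image of the copy of $k\in K$ on a proper cone.
This does not depend on the cone, and the image of $\chi$ generates $F/\D(F)$.
As $\D(F)$ is open, it contains the copy of $B$ on any sufficiently deep cone.
So $\chi$ factors through the abelianisation of $K/B=C_d\wr C_d$.
That is, $\chi=\bar\chi\circ(s_0,s_1)$ for a homomorphism $\bar\chi$ defined on $(\Z/d\Z)^2$.

Since $V_{d,r}\le\D(F)$, we have $\chi(k)=\sum_a\chi(k|_a)$ in additive notation.
As $s_2=s_1-s_0$ on $K$, this says that $\bar\chi(x,y)=\bar\chi(y,y-x)$ for all $x,y$.
So $\bar\chi(x-y,x)=0$ for all $x,y$, and $\chi$ is trivial.
\end{proof}

\section{Not every lattice arises from a finite self-similar group}

The lattices of Proposition~\ref{prop:finite} all have solvable word problem.
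To obtain others, we let a compact group act on a tree of infinite degree, an idea due to Smith \cite{Smith}.

\begin{proposition}\label{prop:embed}
Every finitely generated group embeds in a lattice of a simple group in $\sA$.
\end{proposition}

\begin{proof}
Embed the given group in an infinite, finitely generated, perfect group $\Lambda_0$.
Let $\Lambda=\Lambda_0\times\Lambda_0$, and let $e$ be the automorphism that exchanges the factors.
Let $X=\Lambda^*\sqcup\Lambda^\N$ be the set of finite and infinite words over the alphabet $\Lambda$.
Give it the topology generated by the cones $wX$ and their complements.
Then $X$ is a Cantor set, and each non-empty open set contains a cone.
As before, write $c_w(x)=wx$.

Let $K$ be the profinite group of all automorphisms of the tree $\Lambda^*$ whose local permutation at each vertex is $1$ or $e$.
Let $\Lambda$ act by left multiplication on the first letter.
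Then $L=\Lambda K$ is a group, and its sections at non-empty words lie in $K$.
Let $F$ consist of the homeomorphisms of $X$ that agree near each point with some $c_v\ell c_w^{-1}$, where $\ell\in L$.
This is a piecewise full group acting minimally.

For a finite rooted subtree $R$, let $K(R)\le K$ consist of the elements with trivial local permutations on $R$.
It is the product of the copies of $K$ on the cones $uX$, where $u$ ranges over the minimal words outside $R$.
These subgroups form a base of identity neighbourhoods in $K$.
Given $f\in F$ and a large enough $R$, the map $f$ has the form $c_{f(u)}kc_u^{-1}$ with $k\in K$ on each of these cones.
So conjugation by $f$ is a topological isomorphism $K(R)\to K(fR)$.
Thus $F$ is a non-discrete t.d.l.c.\ group in which $K$ is open.
The coset $fK$ is determined by the restriction of $f$ to $R$ and the finitely many induced permutations of children, which lie in $\Lambda\rtimes\langle e\rangle$ up to finitely many changes.
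So $F$ is second-countable.

To see that $F$ is admissible, fix distinct letters $i$ and $j$.
Let $t$ exchange $X\setminus iX$ with its image under $c_i$, and let $t'$ exchange the prefixes $j$ and $ii$.
The subgroup $H=\langle L,t,t'\rangle$ is open and compactly generated.
The map $c_i$ agrees with $t$ outside $iX$.
On $iX$ it agrees with $t'\lambda$, where $\lambda=ji^{-1}\in\Lambda$.
Since $\Lambda$ is transitive on letters, every $c_w$ is piecewise-$H$, and so $F=\Full(H)$.
The same formulas show that the Boolean algebra generated by the $H$-translates of $iX$ is closed under taking images by every $c_w$.
It therefore contains all cones, and $H$ is expansive.

For $f\in F$ and $x\in\Lambda^*$, there is a permutation $\rho\in\Lambda\rtimes\langle e\rangle$ of the alphabet such that $f(xa)=f(x)\rho(a)$ for all but finitely many letters $a$.
It is unique, because distinct elements of $\Lambda\rtimes\langle e\rangle$ differ at infinitely many letters.
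Let $\sigma(f,x)$ be the image of $\rho$ in $\langle e\rangle$.
Then $\sigma(fg,x)=\sigma(f,gx)\sigma(g,x)$, so
\[
P=\{f\in F:\sigma(f,x)=1\text{ for all }x\in\Lambda^*\}
\]
is a subgroup.
Each function $\Lambda^*\to\langle e\rangle$ equals $\sigma(k,\cdot)$ for exactly one $k\in K$.
Hence $P\cap K=\{1\}$ and $F=PK$, so $P$ is a cocompact lattice in $F$.
Finally, $P\cap\D(F)$ is a lattice in the simple group $\D(F)$, and it contains the perfect group $\Lambda$.
\end{proof}

\end{document}
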